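\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\ep}{\epsilon}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Divs}{\operatorname{div}_*}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\begin{document}

\title{The Lynden-Bell--Pringle equation as the thin-disk limit of the compressible Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
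\maketitle

\begin{abstract}
We study the three-dimensional compressible Navier--Stokes system for a locally isothermal gas which orbits a point mass in a wedge of opening angle of order $\ep$. The Mach number is $\ep^{-1}$, the Reynolds number is of order $\ep^{-2}$, and the shear and bulk viscosity parameters $\alpha,\alpha_b$ are at most $1/10$. For $\alpha_b>\frac23\alpha$ we justify the standard model of a thin accretion disk. Well-prepared data, which need not be axisymmetric or close to a steady state, generate global classical solutions. Up to an error of order $\ep^2$, uniformly in time, the rotation is Keplerian, the vertical profile is hydrostatic, and the surface density solves the Lynden-Bell--Pringle diffusion equation. The threshold is sharp: for $\alpha_b<\frac23\alpha$ the steady disk is nonlinearly unstable.
\end{abstract}

\section{Introduction}

Accretion disks feed young stars, compact objects in close binaries and black holes. Their standard theory \cite{Lu,SS,LP,Pr} rests on three assertions. The gas moves on circular Keplerian orbits, it is in hydrostatic balance in the vertical direction, and its surface density $\Sigma$ evolves slowly according to the Lynden-Bell--Pringle equation
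\begin{equation}\label{LBP}
\pa_\tau\Sigma=\frac3R\,\pa_R\Big(R^{1/2}\pa_R\big(\nu R^{1/2}\Sigma\big)\Big).
\end{equation}
Here $R$ is the distance from the central mass and $\nu$ is the rescaled kinematic viscosity. We derive all three assertions from the equations of a viscous gas in three dimensions.

Let $R=|x|$, and let $\theta$ and $\varphi$ be the longitude and the latitude of $x\in\R^3\setminus\{0\}$. The gas fills the wedge $\Omega_\ep=\{|\varphi|<\ep\ell\}$, where $\ell>0$ is fixed. Its density $\vr$ and velocity $u$ satisfy
\begin{gather}
\pa_t\vr+\Div(\vr u)=0,\label{ns1}\\
\pa_t(\vr u)+\Div(\vr u\otimes u)+\nabla p=\Div\mathbb S+\vr\nabla\frac1{|x|}.\label{ns2}
\end{gather}
The constitutive laws are those of a locally isothermal $\alpha$-disk of aspect ratio $\ep$,
\begin{equation}\label{ns3}
p=\frac{\ep^2\vr}{R},\qquad
\mathbb S=R^{3/2}p\Big[\alpha\Big(\nabla u+\nabla u^T-\frac23\Div u\,\mathbb I\Big)+\alpha_b\Div u\,\mathbb I\Big].
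\end{equation}
On the two conical walls we impose the slip condition
\begin{equation}\label{ns4}
u\cdot n=0,\qquad (\mathbb Sn)\times n=0.
\end{equation}
There is no radial boundary, and the gas falls onto the point mass. The pressure scale height is $\ep R$, and the expected limit is \eqref{LBP} with $\tau=\ep^2t$ and $\nu=\alpha R^{1/2}$.

A rigorous derivation of the disk equations was the goal of Ducomet, Caggio, Ne\v casov\'a and Pokorn\'y \cite{DCNP}. Building on \cite{BFN,MN}, they proved that weak solutions in a thin layer converge to a strong solution of the planar Navier--Stokes--Fourier--Poisson system as long as the latter exists. Radiation is added in \cite{DNPR}, and other thin-domain limits are treated in \cite{CDNS,CM}. In \cite{DCNP} the Mach and Reynolds numbers are fixed, so the limit is again a Navier--Stokes system. An accretion disk, however, is thin because its Mach number is large, and it accretes only after about $\ep^{-2}$ revolutions. The relative entropy method loses a constant factor in each revolution and does not reach this time scale. To our knowledge, \eqref{LBP} has so far been obtained from the Navier--Stokes system only formally, even for axisymmetric flows.

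The formal theory is well developed. Expansions of steady disks in $\ep$ are given in \cite{Ur,KK}, and radially self-similar flows in \cite{NY}. Astrophysicists also know that viscosity can excite epicyclic waves. This viscous overstability was found by S.~Kato \cite{Ka}; for its suppression by bulk viscosity see \cite{Og,LO}. The value $\frac23\alpha$ in our theorems is the one predicted by that linear long-wave theory. On the mathematical side, the closest stability results at high Reynolds number concern the compressible plane Couette flow \cite{ADM,HLX,LWZ,LWXZ}.

Our main tool is an estimate for the linearized system which is global in time and loses only $\ep^{-2}$. We first prove that the vertically stratified shearing sheet (cf.\ \cite{GL}) is stable to axisymmetric waves of every length. We then construct a modified relative energy, given by an operator-valued Fourier multiplier, which controls all perturbations except three slow modes. These are either damped by phase mixing or governed by two scalar equations, namely \eqref{LBP} and an equation for the eccentricity of the orbits. We borrow compensating functionals from \cite{SK}, ghost weights from \cite{Al,BGM}, and the treatment of normal derivatives from \cite{MaNi}. The instability proof follows the scheme of \cite{Gr}.

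Section \ref{s2} contains the hypotheses, the target system and the results. The modified relative energy inequality is derived in Section \ref{s3}. Sections \ref{s4} and \ref{s5} contain the proofs of the two theorems.

\section{Hypotheses and the target system}\label{s2}

\subsection{Constitutive hypotheses}

We always assume
\begin{equation}\label{hyp}
0<\alpha\le\tfrac1{10},\qquad 0\le\alpha_b\le\tfrac1{10},
\end{equation}
and we put $\lambda=\alpha_b-\frac23\alpha$ and $\beta=2\alpha+\lambda>0$. Apart from numerical ones, all constants may depend on $\alpha,\alpha_b,\ell$ and on the initial surface density, but not on $\ep$. For functions of $\zeta\in(-\ell,\ell)$ we write
\[
\av f=\frac1{\gamma_\ell}\int_{-\ell}^{\ell}f e^{-\zeta^2/2}d\zeta,\qquad
\gamma_\ell=\int_{-\ell}^{\ell}e^{-\zeta^2/2}d\zeta,\qquad \delta=\pa_\zeta-\zeta .
\]
All $L^2$ norms in $\zeta$ refer to this Gaussian measure, for which $-\delta$ is the formal adjoint of $\pa_\zeta$. Note that $\delta\pa_\zeta=\pa_\zeta\delta+1$.

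\subsection{Formal scaling analysis}

Put $s=\log R$, $y=e^{3s/2}$, $\zeta=\varphi/\ep$ and
\[
\vr=\frac{R^{-3/2}e^q}{\ep\gamma_\ell},\qquad
u=R^{-1/2}(v_1e_R+v_2e_\theta+v_3e_\varphi),\qquad v_2=\varpi\cos\varphi .
\]
Let $(\pa_1,\pa_2,\pa_3)=(\pa_s,\pa_\theta/\cos\varphi,\pa_\varphi)$, $\mathfrak t=\tan\varphi$ and $D_v=y\pa_t+v_j\pa_j$. System \eqref{ns1}--\eqref{ns3} becomes the following system for $U=(q,v_1,\varpi,v_3)$:
\begin{equation}\label{sys}
\begin{aligned}
D_vq+\pa_jv_j-\mathfrak tv_3&=0,\\
D_vv_1-\tfrac12v_1^2-v_2^2-v_3^2+1&=\ep^2\big[(\pa_j+\pa_jq)T_{1j}-\tfrac12T_{11}-T_{22}-T_{33}-\mathfrak tT_{13}\big],\\
D_vv_2+\tfrac12v_1v_2-\mathfrak tv_2v_3&=\ep^2\big[(\pa_j+\pa_jq)T_{2j}+\tfrac12T_{12}-2\mathfrak tT_{23}\big],\\
D_vv_3+\tfrac12v_1v_3+\mathfrak tv_2^2&=\ep^2\big[(\pa_j+\pa_jq)T_{3j}+\tfrac12T_{13}+\mathfrak t(T_{22}-T_{33})\big].
\end{aligned}
\end{equation}
Here $T=-\mathbb I+2\alpha e+\lambda(\operatorname{tr}e)\mathbb I$, with the symmetric strain
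\begin{gather*}
e_{11}=\pa_1v_1-\tfrac12v_1,\qquad e_{22}=\pa_2v_2+v_1-\mathfrak tv_3,\qquad e_{33}=\pa_3v_3+v_1,\\
2e_{1j}=\pa_1v_j+\pa_jv_1-\tfrac32v_j\quad(j=2,3),\qquad 2e_{23}=\cos\varphi\,\pa_3\varpi+\pa_2v_3 .
\end{gather*}
The system is quadratic in $U$ and contains $q$ only through its derivatives. Condition \eqref{ns4} reads
\begin{equation}\label{bc}
\pa_\zeta v_1=\pa_\zeta\varpi=v_3=0\qquad\text{at }\zeta=\pm\ell .
\end{equation}

Let $h=\ep^2$ and $\tau=ht$. We look for solutions of the form
\begin{equation}\label{ans}
q=-\tfrac12\zeta^2+Q,\qquad v_1=hV_1,\qquad \varpi=1+hW,\qquad v_3=\ep hV_3,
\end{equation}
where $Q,V_1,W,V_3$ depend on $(\tau,s,\zeta)$. Divide the first three equations of \eqref{sys} by $h$ and the last by $\ep$. The resulting system is smooth in $h$ up to $h=0$, where it reduces to $\pa_\zeta Q=0$, that is $Q=a(\tau,s)$, and
\begin{gather}
\zeta^2-2W=\tfrac52-a_s+\alpha\delta\pa_\zeta V_1,\qquad
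V_1=-3\alpha(a_s+\tfrac12)+2\alpha\delta\pa_\zeta W,\label{f1}\\
y\pa_\tau a+(\pa_s+a_s)V_1+\delta V_3=0.\label{f2}
\end{gather}
Taking means, we get $\av{V_1}=-3\alpha(a_s+\frac12)$ and
\begin{equation}\label{f3}
y\pa_\tau e^a=3\alpha(\pa_s^2+\tfrac12\pa_s)e^a .
\end{equation}
This is \eqref{LBP} for $\Sigma=R^{-1/2}e^a$.

\subsection{Target system}

We assume that
\begin{equation}\label{data}
\Sigma_0\in C^\infty(0,\infty),\quad \Sigma_0>0,\quad R^{1/2}\Sigma_0\text{ is constant near $0$ and equals $1$ near }\infty.
\end{equation}
Thus the disk is fed from infinity at a constant rate and is arbitrary on a compact range of radii. The value $1$ is only a normalization, since the system is invariant under multiplication of $\vr$ by a constant.

In the variable $y$, equation \eqref{f3} is $\pa_\tau e^a=\mathcal Ke^a$, where $\mathcal K=c_*(y\pa_y^2+\frac43\pa_y)$ and $c_*=27\alpha/4$. Let $\cS$ be the class of smooth functions of $(\tau,y,\zeta)\in[0,\infty)^2\times[-\ell,\ell]$ such that, for all $j,k,l,M$,
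\[
|\pa_\tau^j\pa_y^k\pa_\zeta^lf|\le C(1+\tau)^{-1-j-k}\Big(1+\frac y{1+\tau}\Big)^{-M}.
\]
Let $\cS_0$ be the ideal of those $f\in\cS$ which vanish at $y=0$. The operators $\pa_s$ and $y\pa_\tau$ map $\cS$ into $\cS_0$, and $\cS_0\subset L^2(d\tau\,ds\,d\zeta)$.

\begin{Lemma}\label{Lkim}
If $g_0\in C_c^\infty[0,\infty)$ and $f=f(\tau,y)\in\cS_0$, then the problem $\pa_\tau g=\mathcal Kg+f/y$, $g(0)=g_0$, has a unique solution $g\in\cS$.
\end{Lemma}
\begin{proof}
In the variable $\sqrt y$, the operator $\mathcal K$ is a multiple of the radial Laplacian in dimension $8/3$. The Hankel transform is an automorphism of the even Schwartz functions. It therefore gives a unique solution which is smooth and rapidly decreasing in $y\ge0$, locally uniformly in $\tau$.

The function $\pa_y^kg$ solves the same type of equation with $\frac43$ replaced by $\nu_k=\frac43+k$. The maximum principle applies without a condition at $y=0$. Put
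\[
x=\frac{y}{c_*(1+\tau)},\qquad \eta=\frac{x}{M+1+x},\qquad \Phi=(1+\tau)^{-1-k}(M+1+x)^{-M}.
\]
For large $M$,
\[
\frac{1+\tau}\Phi\big(\pa_\tau-c_*(y\pa_y^2+\nu_k\pa_y)\big)\Phi=-1-k+\frac{M\nu_k}{M+1}(1-\eta)+M\eta^2\ge\frac14 .
\]
Since $(1+\tau)f/y\in\cS$, we obtain $|\pa_y^kg|\le C\Phi$. The equation then bounds the $\tau$-derivatives.
\end{proof}

By this lemma and the maximum principle, the datum \eqref{data} generates a positive solution $\Sigma=R^{-1/2}e^a$ of \eqref{LBP} with $a\in\cS$. It is the solution with zero torque at the centre, and it is our target.

\begin{Proposition}\label{Papp}
Let $\ep$ be small.

{\rm(a)} Problem \eqref{sys}, \eqref{bc} has an exact solution $U^*_\ep$ of the form \eqref{ans}, in which $V_3=0$, $\av Q=0$, and $Q,V_1,W$ are smooth functions of $(h,\zeta)$ only. We call it the steady disk.

{\rm(b)} For every $N$ there is $\bar U$ of the form \eqref{ans} which satisfies \eqref{bc} and solves \eqref{sys} up to $h^N$ times a bounded family in $\cS_0$. Its profiles differ from those of $U_\ep^*$ by polynomials in $h$ with coefficients in $\cS_0$, except that $Q$ also contains $\zeta$-independent terms of class $\cS$. Moreover $Q=a+O(h)$ and $\av{V_1}=-3\alpha(a_s+\frac12)+O(h)$.
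\end{Proposition}
\begin{proof}
For $\mathcal V=iV_1+2W$, system \eqref{f1} is the Neumann problem
\begin{equation}\label{cV}
(1-i\alpha\delta\pa_\zeta)\mathcal V=\zeta^2-\tfrac52+a_s-3i\alpha(a_s+\tfrac12),
\end{equation}
which is uniquely solvable. In (a) the continuity equation holds identically. At $h=0$ the linearization of the other equations is triangular and invertible: the last one determines $Q$, and \eqref{cV} determines $\mathcal V$. The implicit function theorem gives (a).

For (b), add $\sum_kh^k(Q^k,V_1^k,W^k,V_3^k)$ to the profiles of $U_\ep^*$. Since $U^*_\ep$ is exact and only derivatives of $Q$ occur, all source terms lie in $\cS_0$. At order $k$ the last equation determines $Q^k$ up to a function $a_k(\tau,s)$. Then \eqref{cV} gives $V_1^k=-3\alpha\pa_sa_k$ and $W^k=\frac12\pa_sa_k$, up to known terms in $\cS_0$. The continuity equation can be solved for $V_3^k$ vanishing on both walls if and only if its mean is zero. For $k=0$ this is \eqref{f3}, so $a_0=a$. For $k\ge1$ it is an equation $y(\pa_\tau-\mathcal K)(e^aa_k)=f_k\in\cS_0$, which Lemma \ref{Lkim} solves with zero initial datum.
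\end{proof}

We extend the coefficients of $\bar U$ smoothly to $\tau\ge-1$ by a linear extension operator acting in $\tau$. By Taylor's formula the error remains $O(h^N)$ for $t\ge-1$.

\subsection{Main result}

We measure velocity perturbations in units of the sound speed and lengths in units of the thickness. For $Z=(\sigma,w_1,w_2,w_3)$ we write
\[
U\oplus Z=U+(\sigma,\ep w),\qquad d=(d_1,d_2,d_3)=(\ep\pa_s,\ep\pa_\theta,\pa_\zeta).
\]
The $C^k$ norms below refer to the variables $(s,\theta,\zeta)$.

\begin{Theorem}\label{main}
Assume \eqref{hyp}, \eqref{data}, $\alpha_b>\frac23\alpha$ and $\ell\le1$, and let $s_0>0$. There are an absolute integer $k$ and constants $C,\ep_0>0$ such that the following holds for $\ep\le\ep_0$.

{\rm(i)} Problem \eqref{ns1}--\eqref{ns4} has an axisymmetric classical solution $U_\ep$ on $[0,\infty)\times\overline{\Omega}_\ep\setminus\{x=0\}$. For every
\[
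Z^{\rm in}\in C_c^\infty\big((-s_0,s_0)\times\T\times(-\ell,\ell)\big),\qquad \|Z^{\rm in}\|_{C^k}\le\ep^8,
\]
it has a global classical solution $U_\ep\oplus Z$ with $Z(0)=Z^{\rm in}$, and
\[
(1+|s|)^{-1/2}|\sigma|+|w|+|dZ|\le C\ep^4 .
\]

{\rm(ii)} Let $\Sigma$ be the solution of \eqref{LBP} with datum $\Sigma_0$, evaluated at $(\ep^2t,R)$. Each of the solutions in {\rm(i)} satisfies, for all $t\ge0$ and $x\in\Omega_\ep$,
\begin{gather}
\Big|\log\vr-\log\Big(\frac{\Sigma}{\ep\gamma_\ell R}\,e^{-\varphi^2/2\ep^2}\Big)\Big|\le C\ep^2(1+|\log R|)^{1/2},\label{r1}\\
|u-R^{-1/2}e_\theta|\le C\ep^2R^{-1/2},\qquad
\Big|\av{u\cdot e_R}+\frac{3\ep^2}{R^{1/2}\Sigma}\pa_R\big(\nu R^{1/2}\Sigma\big)\Big|\le C\ep^4R^{-1/2}.\label{r2}
\end{gather}

{\rm(iii)} As $t\to\infty$, each of them converges to $U_\ep^*$, uniformly on bounded intervals of $s$.

The same statements hold for every $\ell>0$ if $Z^{\rm in}$ is $\pi$-periodic in $\theta$.
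\end{Theorem}

For $\Sigma_0=R^{-1/2}$ the construction gives $U_\ep=U^*_\ep$, so the steady disk is asymptotically stable. On the other side of the threshold this fails.

\begin{Theorem}\label{inst}
Assume \eqref{hyp} and $\alpha_b<\frac23\alpha$. Let $\ell,\vartheta>0$ and $N,k\in\mathbb N$. There is $C>0$ such that for every small $\ep$ there is a smooth axisymmetric $Z^{\rm in}$, compactly supported in $\{|s|<1,\ |\zeta|<\ell\}$, with $\|Z^{\rm in}\|_{C^k}\le\ep^N$ and the following property. No axisymmetric classical solution $U^*_\ep\oplus Z$ with $Z(0)=Z^{\rm in}$ satisfies
\begin{equation}\label{close}
|Z|+|dZ|\le\ep^\vartheta\qquad\text{for }|s|\le1,\quad 0\le t\le C\log(1/\ep).
\end{equation}
\end{Theorem}

\begin{Remark}\rm
No smallness is required of $\Sigma_0$, and $\alpha$ may be arbitrarily small. The data are, however, well prepared, and we have not optimized the exponent $8$. Unlike \cite{DCNP}, we prescribe the temperature and omit self-gravity. We take the $\alpha$-law as a constitutive relation and do not derive it from turbulence. The case $\alpha_b=\frac23\alpha$ remains open.
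\end{Remark}

\begin{Remark}\rm
The restriction $\ell\le1$ is used only in \eqref{ImS}, to control eccentric perturbations near the point mass.
\end{Remark}

\section{Modified relative energy inequality}\label{s3}

\subsection{Equations for the perturbation}

Insert $U=\bar U\oplus Z$ into \eqref{sys}, divide the momentum equations by $\ep$, and divide the azimuthal one also by $\cos\varphi$. Put
\[
D=y\pa_t+\pa_\theta,\quad d_h=(d_1,d_2),\quad \Divs w=d_1w_1+d_2w_2+\delta w_3,\quad e(w)=\tfrac12(dw+dw^T).
\]
The principal part is the operator of the stratified shearing sheet,
\[
LZ=\Big(-\Divs w,\ \ (2w_2,-\tfrac12w_1,0)-d\sigma-\tfrac32\alpha(d_2\sigma,d_1\sigma,0)+\Divs\big(2\alpha e(w)+\lambda(d\cdot w)\mathbb I\big)\Big),
\]
with the boundary conditions
\begin{equation}\label{bcw}
\pa_\zeta w_1=\pa_\zeta w_2=w_3=0\qquad\text{at }\zeta=\pm\ell .
\end{equation}
If $E$ denotes the error of $\bar U$, the system reads
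\begin{equation}\label{nl}
\mathcal N(Z):=P_{w,0}Z-(0,\mathcal Q(Z,Z))=-E,
\end{equation}
where, for a vector field $b$ and a number $\kappa\ge0$,
\begin{equation}\label{P}
P_{b,\kappa}Z=(D+\kappa-L)Z+\big((\bar b+b)\cdot d\sigma+\ep a_sw_1+\ep^2\bar c\cdot w,\ -\ep\mathcal RZ\big).
\end{equation}
The parameter $\kappa$ will serve to construct solutions. The following facts are read off from \eqref{sys} and \eqref{ans}.
\begin{itemize}
\item The field $\bar b=\ep^{-1}(\bar v_1,\bar\varpi-1,\bar v_3)$ is $O(\ep)$ and tangent to the walls.
\item $\mathcal Q$ is a combination of products of $(w,dw)$ with $(w,dw,d\sigma)$.
\item $\mathcal RZ$ is a combination of $w,dw,d_hdw,d\sigma$. In its first two components the coefficients of $w_1,w_2$ are $O(\ep)$, and the coefficient of $\pa_\zeta\sigma$ vanishes on the walls.
\item All coefficients are smooth in $(\ep,\tau,s,\zeta)$. They are bounded with all derivatives, including powers of $y\pa_\tau$, and they differ from those of the steady disk by elements of $\cS_0$.
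\end{itemize}

Let $\|\cdot\|$ be the $L^2$ norm in $(t,s,\theta,\zeta)\in\R^2\times\T\times(-\ell,\ell)$. Let $\|f\|_m=\sum_{|\Gamma|\le m}\|\Gamma f\|$, where $\Gamma$ runs over the words in $\pa_t,D,d_1,d_2,d_3$. The only nonzero commutator of these fields is
\begin{equation}\label{comm}
[d_1,D]=\tfrac32(\ep D-d_2).
\end{equation}
Sobolev's embedding in the variables $(t,s/\ep,\theta/\ep,\zeta)$ gives
\begin{equation}\label{sob}
\|f\|_{L^\infty}\lesssim\ep^{-1}\|f\|_3,\qquad \|fg\|_m\lesssim\ep^{-1}\|f\|_m\|g\|_m\quad(m\ge6).
\end{equation}
For $Z=(\sigma,w)$ and $F=(f,g)$ put
\[
\tn Z_m=\|w\|_m+\|dZ\|_m+\|d^2w\|_m+\|DZ\|_m,\qquad |F|_m=\|F\|_m+\|df\|_m .
\]
Fix $t_0\in\{-1,0\}$. Let $\cX_m$ be the Banach space of real $Z\in L^2_{\rm loc}$ which vanish for $t\le t_0$, satisfy \eqref{bcw} and have $\tn Z_m<\infty$. We do not require $\sigma\in L^2$, because a perturbation changes the accretion rate at the centre.

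In Sections \ref{s3} and \ref{s4} we fix $m\ge6$ and $\kappa_1\geq1$, take $\ep$ small, and write $P=P_{b,\kappa}$, where
\begin{equation}\label{b}
0\le\kappa\le\kappa_1,\qquad \|b\|_m+\|db\|_m\le2\ep^4,\qquad b_3=0\text{ on the walls}.
\end{equation}
All constants are uniform in $b$ and $\kappa$. The operator $D$ is skew-adjoint. Energy identities are justified by cutting off, mollifying and Friedrichs' lemma, since $\bar b+b$ is Lipschitz and tangent to the walls.

\subsection{The local operator}

Replace $d_h$ by $i\xi$, $\xi\in\R^2$. We get an operator $L(\xi)$ on $H=L^2(-\ell,\ell)^4$, whose norm we denote by $|\cdot|$. It is defined by a sectorial form on $V=\{w\in H^1,\ w_3(\pm\ell)=0\}$, with $|Z|_V^2=|Z|^2+|dw|^2$, and it generates an analytic semigroup. The differences $L(\xi)-L(\xi')$ map $V$ into $H$.

Let $\Lambda=|\xi|^2-\delta\pa_\zeta$ with Neumann conditions and $\psi=(1+\Lambda)^{-1}\sigma$. Define the Hermitian operator $M_\infty(\xi)$ by
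\[
(M_\infty Z,Z)=|Z|^2+2\Re(w,d\psi).
\]
Since $|d\psi|\le\frac12|\sigma|$, we have $\frac12\le M_\infty\le\frac32$.

\begin{Lemma}\label{LK}
For either sign of $\lambda$, and uniformly in $\xi$,
\begin{equation}\label{K}
\Re(M_\infty LZ,Z)\le-c|Z|_V^2+C\big(|w|^2+|(1+\Lambda)^{-1/2}\sigma|^2\big).
\end{equation}
\end{Lemma}
\begin{proof}
Integration by parts gives
\[
2(e(w),e(\tilde w))=(dw,d\tilde w)+(\Divs w,\Divs\tilde w)-(w_3,\tilde w_3),
\]
and $\Divs d\psi=\psi-\sigma$. Hence, up to $O\big((|w|+|(1+\Lambda)^{-1/2}\sigma|)|Z|_V\big)$, the left side of \eqref{K} is at most
\[
-\alpha|dw|^2-(\alpha+\lambda)|\Divs w|^2+\tfrac3{\sqrt2}\alpha|\sigma||dw|-(1-\tfrac32\alpha)|\sigma|^2+\beta|\sigma||\Divs w| .
\]
Since $\beta\le4(\alpha+\lambda)$, this is at most $-\frac\alpha2|dw|^2-(1-\frac{15}4\alpha-\beta)|\sigma|^2$. The last bracket is positive by \eqref{hyp}.
\end{proof}

The last term of \eqref{K} is a compact form on $V$, and it is absorbed for large $|\xi|$. Hence the spectrum of $L(\xi)$ in some half-plane $\Re\mu\ge-c$ consists of finitely many eigenvalues of finite multiplicity. They depend continuously on $\xi$ \cite[Ch.~VII]{TK}, and there are none for large $|\xi|$. If the spectrum lies in $\Re\mu<\gamma$, where $\gamma\ge0$, then for large $C$
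\begin{equation}\label{lyap}
N=I+C\int_0^\infty e^{-2\gamma t}e^{tL^*}e^{tL}dt\qquad\text{satisfies}\qquad\Re(N(L-\gamma)Z,Z)\le-c|Z|_V^2 .
\end{equation}
The same $N$ works for nearby $\xi$.

Let $\Pi Z=(\av\sigma,\av{w_1},\av{w_2},0)$ and $\Pi^\perp=I-\Pi$. The projection $\Pi$ commutes with $L_0=L(0)$. On its range $L_0$ has the eigenvalues $ij$, $j=0,\pm1$, with right and left eigenvectors
\[
r_0=(1,0,0,0),\quad r_{\pm1}=(0,\mp i,\tfrac12,0),\qquad \pi_0Z=\av\sigma,\quad \pi_{\pm1}Z=\tfrac12\av{\pm iw_1+2w_2}.
\]

\begin{Lemma}\label{Lspec}
The spectrum of $L_0$ on $\Pi^\perp H$ lies in $\Re\mu<0$. If $\lambda\ge0$, so does the spectrum of $L(k,0)$, for every $k\ne0$ and every $\ell>0$.
\end{Lemma}
\begin{proof}
Let $h_n$ be the orthonormal Neumann eigenfunctions of $-\delta\pa_\zeta$, with eigenvalues $l_n^2$ and $l_0=0$. The functions $h_n'/l_n$, $n\ge1$, form the Dirichlet eigenbasis, with eigenvalues $l_n^2-1$. In particular $l_n>1$ for $n\ge1$.

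For $k=0$, the pair $(w_1,w_2)$ decouples and gives the eigenvalues $\pm i-\alpha l_n^2$. An eigenfunction $(\sigma,w_3)$ satisfies $\Re\mu\,|Z|^2=-\beta|w_3'|^2$. So $\Re\mu\ge0$ forces $w_3=0$ and $\sigma$ constant.

Let $k\ne0$. By continuation from large $|k|$, it suffices to exclude eigenvalues $\mu=i\omega$, $\omega\in\R$. Write $u=w_1$, $Y=2w_2$, $\mathbf u=(w_1,w_3)$ and $\nabla=(ik,\pa_\zeta)$. Expand $\sigma,u,Y$ in the Neumann basis and $w_3$ in the Dirichlet basis, with coefficients $\sigma_n,u_n,Y_n,z_n$, where $z_0=0$. Put $l=l_n$ and $K^2=k^2+l^2$. Then
\begin{gather}
\mu\sigma_n=-iku_n+lz_n,\qquad(\mu+\alpha K^2)Y_n=-u_n-3\alpha ik\sigma_n,\label{e1}\\
\mu(\mathbf u,\tilde{\mathbf u})-(Y,\tilde u)+(\nabla\sigma,\tilde{\mathbf u})+2\alpha(e(\mathbf u),e(\tilde{\mathbf u}))+\lambda(\nabla\cdot\mathbf u,\nabla\cdot\tilde{\mathbf u})=0\label{e2}
\end{gather}
for all tangent fields $\tilde{\mathbf u}$. Moreover,
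\[
2|e(\mathbf u)|^2=\sum_n\Big(2k^2|u_n|^2+|lu_n+ikz_n|^2+2(l^2-1)|z_n|^2\Big).
\]

\emph{Case $|\omega|\ge1$.} Take the real part of \eqref{e2} with $\tilde{\mathbf u}=\mathbf u$, and eliminate $\sigma,Y$ by \eqref{e1}. With $N=(\omega^2+\alpha^2K^4)^{-1}<1$, $A=lu_n$ and $B=ikz_n$, we get
\[
\sum_n\Big(2k^2(1-N)|u_n|^2+2(l^2-1)|z_n|^2+(1+N)|A|^2+|B|^2+\Re(\chi B\bar A)\Big)\le0,
\]
where $\chi=2-3N-3iN\alpha K^2/\omega$. Now $|\chi|^2=4-12N+9N/\omega^2\le4$, so the last three terms have a nonnegative sum. Hence $\mathbf u=0$, and \eqref{e1} gives $Z=0$.

\emph{Case $|\omega|\le1$.} Take $\tilde{\mathbf u}=\mathbf u+3\alpha\nabla\psi$, add the second equation of \eqref{e1} tested with $Y$, take the real part and divide by $\alpha$. Put $g=(1+K^2)^{-1}$, so that $\psi_n=g\sigma_n$. The $n$-th term of $(e(\mathbf u),\nabla^2\psi)$ is $(K^2\mu\sigma_n-lz_n)\bar\psi_n$. We obtain
\begin{multline*}
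\sum_n\Big(K^2|Y_n|^2+3g(K^2-\omega^2)|\sigma_n|^2+3K^2g\Re(ik\sigma_n\bar Y_n)\Big)+2|e(\mathbf u)|^2\\
-6\alpha\sum_{n\ge1}g\Re(iku_n\bar\sigma_n)\ \le\ \tfrac94\alpha\lambda|\nabla\cdot\nabla\psi|^2\ \le\ \tfrac92\alpha\lambda\sum_n\big(k^4+l^2(l^2-1)\big)g^2|\sigma_n|^2 .
\end{multline*}
Move everything to the left, and consider each mode separately.

For $n\ge1$ put $A=K|Y_n|$, $B^2=g(K^2-1)|\sigma_n|^2$ and $x=K\sqrt g\in[2^{-1/2},1]$. By \eqref{e1},
\[
\sqrt g\,|u_n|\le(x^{-1}-x+\alpha x)A+3\alpha B .
\]
By \eqref{hyp}, this mode therefore contributes at least
\[
A^2+(3-18\alpha^2-\tfrac92\alpha\lambda)B^2-\big(3x+6\alpha(x^{-1}-x+\alpha x)\big)AB\ \ge\ A^2+2.7B^2-3.1AB,
\]
which is positive definite.

For $n=0$, \eqref{e1} gives $|ku_0|=|\omega\sigma_0|$ and $kY_0=-i\chi\sigma_0$, where now $\chi=(\mu+3\alpha k^2)/(\mu+\alpha k^2)$ and $|\chi|>1$. With $\eta=gk^2\in(0,1)$, the contribution is at least
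\[
\Big(|\chi|^2-\omega^2+\eta\big(3+3\omega^2-3\Re\chi-\tfrac92\alpha\lambda\big)\Big)|\sigma_0|^2 .
\]
The bracket is affine in $\eta$. It is positive at $\eta=0$ and at least $\frac34-\frac92\alpha\lambda>0$ at $\eta=1$.

Thus $\sigma=Y=0$, and \eqref{e1} gives $Z=0$.
\end{proof}

\subsection{Slow modes}

On the Fourier mode $e^{in\theta}$, $n\in\{0,1\}$, write $d_1=\ep\pa_s$, $d_2=i\ep n$, and expand
\begin{equation}\label{exp}
P_{0,\kappa}=y\pa_t+\kappa+in-L_0-\ep L_1-\ep^2L_2-\ep^3L_3^\ep .
\end{equation}
The operator $L_1$ has order one in $\pa_s$, and $L_2,L_3^\ep$ have order at most two. The structure of \eqref{P} gives $\pi_nL_1r_n=0$. Let $\mathcal G_n$ be the reduced resolvent, so that $\mathcal G_n(L_0-in)=I-r_n\pi_n$ and $\mathcal G_nr_n=0$. Put
\begin{equation}\label{Qn}
\pi_n^1=-\pi_nL_1\mathcal G_n,\qquad \mathcal M_n=(\pi_nL_2+\pi_n^1L_1)r_n .
\end{equation}
Then $\pi_n^1$ is a first-order operator in $s$ whose coefficients are bounded functionals on $H$, and $\mathcal M_n$ is a scalar second-order operator. For the steady disk $\mathcal M_n=S_n(\pa_s)$, where $S_n$ is a polynomial. In general
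\begin{equation}\label{pert}
\mathcal M_n=S_n(\pa_s)+\beta_1\pa_s+\beta_0,\qquad \beta_0,\beta_1\in\cS_0,\qquad \beta_0=0\ \text{ if }n=0 .
\end{equation}
Let $\Psi$ solve $-\delta\Psi'=\zeta$, $\Psi(\pm\ell)=0$, and put $\mathsf b=\av{\zeta\Psi}=\av{\Psi'}$.

\begin{Lemma}\label{Lsym}
We have $S_0(z)=3\alpha(z^2+\frac12z)$ and
\begin{multline}\label{S1}
2S_1(z)=-i\big[(z-\tfrac12)(z+2)+\av{\zeta^2}\big]+\alpha(\tfrac92z-2)+\lambda(z-\tfrac12)(z+1)\\
+\mathsf b\,\frac{\beta+\lambda z+i}{\beta-i}\big(2i+2\alpha-\lambda(z-\tfrac12)\big).
\end{multline}
The real part of the leading coefficient $c_1$ of $S_1$ has the sign of $\lambda$. If $\lambda>0$ and $\ell\le1$, then
\begin{equation}\label{ImS}
\Im S_1(ik)\ge\tfrac18(1+k^2)\qquad(k\in\R).
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{Qn}, $S_n(z)$ is given by the solvability condition at order $\ep^2$ for a perturbation $(r_n+O(\ep))e^{zs+in\theta}$ of the steady disk. For $n=0$ the first corrector is $w=\ep z(-3\alpha,\frac12,0)$. The mean of the continuity equation then gives $S_0=3\alpha z^2-\av{V_1}z$, and $\av{V_1}=-\frac32\alpha$.

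For $n=1$ we linearize \eqref{sys}, marking variations by a dot and omitting the exponential. Up to $O(\ep^2)$ we have $\dot v_1=-i$, $\dot v_2=\frac12$, $\dot v_3=\ep\hat w(\zeta)$, and to leading order $\dot q=\hat\sigma(\zeta)$. Thus
\[
\dot e_{11}=-i(z-\tfrac12),\quad\dot e_{22}=-\tfrac i2,\quad\dot e_{33}=\hat w'-i,\quad2\dot e_{12}=\tfrac z2+\tfrac14 .
\]
The continuity equation and the vertical equation give
\[
\hat\sigma=z-\tfrac12+i\delta\hat w,\qquad i\hat w+\zeta+\hat\sigma'=\delta\big(\beta\hat w'-i(\beta+\lambda z)\big).
\]
Hence $\hat w=i\frac{\beta+\lambda z+i}{\beta-i}\Psi$. Add $i$ times the radial equation to twice the azimuthal one and take the mean. The $O(\ep^2)$ corrections of $\dot v_1,\dot v_2$ cancel, and $\av{\delta\dot T_{j3}}=0$ for $j=1,2$. With $\mathcal V$ as in \eqref{cV}, what remains is
\begin{align*}
2S_1={}&\av{(\tfrac12-2z)V_1-i\zeta^2-\hat w(\mathcal V'-4\zeta)}
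+\av{i(z-\tfrac12)\dot T_{11}+i\dot T_{22}-i\dot T_{33}+2z\dot T_{12}}\\
&+\av{\alpha\mathcal V'\hat\sigma'-\big(i(z+2)+3\alpha(z-\tfrac12)\big)\hat\sigma}.
\end{align*}
The three means come from the inertia, from $\dot T$, and from $T_{ij}\pa_j\dot q$. Integration by parts and \eqref{cV} give
\[
\alpha\av{\mathcal V'\hat\sigma'}=i\alpha\av{\hat w\,\pa_\zeta\delta\mathcal V'}=\av{\hat w(\mathcal V'-2\zeta)},
\]
so $\mathcal V'$ drops out. Inserting $\av{\hat\sigma}=z-\frac12$ and the formula for $\hat w$ yields \eqref{S1}.

Next, $\Psi'=1-Ce^{\zeta^2/2}$ for a constant $C$. Hence $1-\mathsf b$ is the reciprocal of the product of the Lebesgue averages of $e^{\zeta^2/2}$ and $e^{-\zeta^2/2}$. Kantorovich's inequality gives $0<\mathsf b\le\tanh^2(\ell^2/4)$. Now
\[
2\Re c_1=\lambda\Big(1-\frac{\mathsf b\lambda\beta}{1+\beta^2}\Big),
\]
and the bracket is positive. For $\ell\le1$ we have $\av{\zeta^2}\le\frac13$ and $\mathsf b\le\frac1{16}$. Therefore, for $\lambda>0$,
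\[
2\Im S_1(ik)\ge k^2+\tfrac23-\tfrac12|k|-\tfrac1{16}\big(1+\tfrac{|k|}{10}\big)\big(2.1+\tfrac{|k|}{10}\big)\ge\tfrac14(1+k^2).\qedhere
\]
\end{proof}

For $\alpha=\lambda=0$ and $\ell=\infty$, formula \eqref{S1} agrees, up to complex conjugation, with the eccentricity equation of \cite[(4)]{TO}.

The second-order parts of the operators in \eqref{Qn} come from $L$ alone. Hence the three eigenvalues of $L(k,0)$ near the imaginary axis are, for small $k$,
\begin{equation}\label{eig}
\mu_j(k)=ij-c_jk^2+O(k^3),\qquad c_0=3\alpha,\quad c_{-1}=\bar c_1 .
\end{equation}

\subsection{Dissipative terms}

We identify a symbol $M(\xi)$ with the corresponding Fourier multiplier. Suppose that $M$ is Hermitian for real $\xi$, and bounded and holomorphic in $|\Im\xi_1|\le\ep$. Put $M^\sharp(\xi)=M(\xi_1+\frac34i\ep,\xi_2)$. Then $M^\sharp y=y^{1/2}My^{1/2}$. After a Fourier transform in $t$, this gives
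\begin{equation}\label{sharp}
\Re(M^\sharp y\pa_tZ,Z)=0\qquad\text{whenever }Z,\ y\pa_tZ\in L^2 .
\end{equation}
This identity is how the differential rotation enters our estimates. We measure the dissipation by
\[
X(Z)=\|dZ\|+\|d^2w\|,\qquad X_0(Z)=\|dw\|+\|d(1+\Lambda)^{-1/2}\sigma\| .
\]
By Poincar\'e's inequality, $\|\Pi^\perp Z\|\lesssim X_0(Z)\lesssim X(Z)$.

\begin{Lemma}\label{LH}
For $Z\in\cX_0$ and $F=PZ$ with $|F|_0<\infty$,
\[
X(Z)\lesssim|F|_0+X_0(Z)+\ep\|w\|,\qquad\|DZ\|\lesssim\|F\|+X(Z)+\|w\| .
\]
\end{Lemma}
\begin{proof}
The second bound follows from the equation, because $\|DZ\|\le\|(D+\kappa)Z\|$.

Put $B=\bar b+b$. Suppose that $\tilde Z,d\tilde w\in L^2$ and that, in the weak sense,
\[
(D+\kappa-L)\tilde Z+(B\cdot d\tilde\sigma,0)=(\tilde f,\ \tilde g_0+d_h\tilde g_1).
\]
Apply $M_\infty^\sharp$, pair with $\tilde Z$, and use \eqref{sharp} and \eqref{K}. The difference $M^\sharp_\infty-M_\infty$ only couples $\tilde\sigma$ with $\tilde w$, and it is $\ep(1+\Lambda)^{-1}$ times a bounded operator. It therefore contributes $O(\|\tilde\sigma\|\|\tilde w\|)$ through $\pa_\theta$, and $O(\ep)(\|\tilde Z\|+\|d\tilde w\|)^2$ through $\kappa-L$. The transport term contributes $O(\ep)\|\tilde Z\|^2$ after integration by parts. Hence
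\[
\|\tilde\sigma\|+\|d\tilde w\|\lesssim\|(\tilde f,\tilde g_0,\tilde g_1)\|+\|\tilde w\|+\|(1+\Lambda)^{-1/2}\tilde\sigma\| .
\]
Use this first for $\tilde Z=d_2Z$ and then, in view of \eqref{comm}, for $\tilde Z=d_1Z$. We get
\[
\|d_h\sigma\|+\|d_hdw\|\lesssim J:=|F|_0+X_0(Z)+\ep(X(Z)+\|w\|).
\]

Now add $\beta\pa_\zeta$ of the continuity equation to the vertical equation. The terms with $\pa_\zeta^2w_3$ cancel, and $\Theta=\beta\pa_\zeta\sigma+w_3$ satisfies
\begin{equation}\label{Theta}
(D+\kappa+B\cdot d+\beta^{-1})\Theta=O(d_hdw,dw,w_3)+\beta\pa_\zeta f+g_3+\ep\,O(w,dZ,d^2w).
\end{equation}
Thus $\|\pa_\zeta\sigma\|\lesssim J$. Finally, pair the $j$-th momentum equation with $-\delta\pa_\zeta w_j$. The contribution of $D+\kappa$ is nonnegative, and the terms $2w_2$, $-\frac12w_1$ give $O(\|\pa_\zeta w\|^2)$. Hence $\|\pa_\zeta^2w\|\lesssim J$. Absorbing $\ep X(Z)$ ends the proof.
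\end{proof}

\subsection{The inequality}

From here to the end of Section \ref{s4} we assume $\lambda>0$. For a Hermitian symbol $M$, write $M'=\pa_{\xi_1}M$ and
\[
\mathcal E[M](Z)=\Re(MLZ,Z)+\tfrac34\xi_2(M'Z,Z)+\tfrac34\ep\Re(iM'L_0\Pi Z,Z).
\]
In the next lemma $X_0$ is taken at fixed $\xi$. For bounded $\xi$ we have $X_0\simeq|\Pi^\perp Z|_V+|\xi||\Pi Z|$, and away from $\xi=0$ we have $X_0\simeq|Z|_V$.

\begin{Lemma}\label{LM}
There is a smooth Hermitian symbol $M(\xi)$, depending on $\ep$, such that
\[
c\le M\le C,\qquad|M'|+|M''|\le\frac C{1+|\xi_2|},\qquad|\Pi^\perp M\Pi|\le C|\xi|,
\]
and $\mathcal E[M](Z)\le-cX_0(Z)^2+C\ep^2|Z|^2$.
\end{Lemma}
\begin{proof}
We first construct a symbol $M_1$ with the first three properties and with
\begin{equation}\label{M1}
\mathcal E[M_1](Z)\le-cX_0(Z)^2+C\big(\ep^2+\xi_2^2\,\mathbf 1_{|\xi|\le\Xi}\big)|Z|^2
\end{equation}
for some $\Xi$.

\emph{Small $\xi$.} Let $\pi_j(k)$ be the left eigenvectors of $L(k,0)$ for $\mu_j(k)$, normalized by $\pi_j(k)r_j=1$. Let $N_0$ be the operator \eqref{lyap} for $L_0$ on $\Pi^\perp H$, with $\gamma=0$. Put
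\[
M_0(k)=\Pi^\perp N_0\Pi^\perp+C_0\sum_j\pi_j(k)^*\pi_j(k).
\]
By \eqref{eig} and $\Re c_j>0$,
\[
\Re(M_0L(k,0)Z,Z)\le-c|\Pi^\perp Z|_V^2+C|k||Z|_V|\Pi^\perp Z|-cC_0k^2\sum_j|\pi_j(k)Z|^2 .
\]
For $C_0$ large and then $k$ small, this is at most $-c(|\Pi^\perp Z|_V^2+k^2|\Pi Z|^2)$.

Take $M_1=M_0(\xi_1)+\ep N_1+\xi_2N_2$, where $N_1,N_2$ are Hermitian operators on $\Pi H$. Then
\begin{align*}
\mathcal E[M_1](Z)={}&\Re(M_0L(\xi_1,0)Z,Z)+O\big((\ep+|\xi_2|)X_0(Z)|Z|\big)\\
&+\Re\big([\ep(B_1+N_1L_0)+\xi_2(B_2+N_2L_0)]\Pi Z,\Pi Z\big),
\end{align*}
where $B_1=\frac34iM_0'(0)L_0$ and $B_2=M_0(0)\pa_{\xi_2}L(0)+\frac34M_0'(0)$. The normalization gives $(M_0'(0)r_j,r_j)=0$, and $\pi_j\pa_{\xi_2}L(0)r_j=0$. So $(B_1r_j,r_j)=(B_2r_j,r_j)=0$. On the other hand, for Hermitian $N$,
\[
((NL_0+L_0^*N)r_j,r_{j'})=i(j-j')(Nr_j,r_{j'}).
\]
We can therefore choose $N_1,N_2$ so that the second line of the formula for $\mathcal E[M_1]$ vanishes. This proves \eqref{M1} near $\xi=0$.

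\emph{Other $\xi$.} Near a point $(k,0)$ with $k\ne0$, use the constant operator \eqref{lyap} with $\gamma=0$, which exists by Lemma \ref{Lspec}. Near a point with $\xi_2\ne0$, use the identity. For large $|\xi|$, use $M_\infty$; here $|M_\infty'|+|M_\infty''|\lesssim|\xi|^{-2}$. Glue these symbols by a finite partition of unity. Its derivatives contribute $O(\ep+|\xi_2|)|Z|^2$ on a compact set away from $0$, so \eqref{M1} holds for all $\xi$.

\emph{The ghost weight.} Let $\chi\ge0$ be a cutoff equal to $1$ on $[-\Xi,\Xi]$. Put $M=GM_1$ with
\[
G=\exp\big(-C_1\xi_2\chi(\xi_2)\arctan\xi_1\big).
\]
Then $\xi_2G'=-C_1\xi_2^2\chi(\xi_2)G/(1+\xi_1^2)$. For large $C_1$ this absorbs the last term of \eqref{M1}. The only other new term is $O(\ep\min(1,|\xi_2|))|Z|^2\lesssim\ep X_0(Z)|Z|$.
\end{proof}

\begin{Proposition}\label{PA}
For $Z\in\cX_0\cap L^2$ and $F=PZ$,
\begin{equation}\label{REI}
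\boxed{\ X(Z)^2+\kappa\|Z\|^2\le C\big(\ep^{-2}|F|_0^2+\ep^2\|Z\|^2\big).\ }
\end{equation}
\end{Proposition}
\begin{proof}
Write $X=X(Z)$. We first remove the term $\ep a_sw_1$ from \eqref{P}. Put
\[
\hat Z=Z-(2\ep a_s\av{w_2},0),\qquad \hat F=(D+\kappa-L)\hat Z .
\]
The function $(D+\kappa)w_2+\frac12w_1$ has norm $O(\|F\|+X+\ep^2\|w\|)$, and $\|w_1-\av{w_1}\|\lesssim X$. Together with the structure of $\mathcal R$, this gives
\[
\|\Pi\hat F\|\lesssim\|F\|+\ep X+\ep^2\|w\|,\qquad\|\hat F\|\lesssim\|F\|+\ep X+\ep\|w\|,
\]
and $X_0(\hat Z-Z)\lesssim\ep X+\ep^2\|w\|$.

Convolve the symbol $M$ of Lemma \ref{LM} in $\xi_1$ with a Gaussian of width $\ep$ and mass one. The result $M_\ep$ is entire in $\xi_1$, and Taylor's formula gives
\[
M_\ep^\sharp=M+\tfrac34i\ep M'+O\big(\ep^2/(1+|\xi_2|)\big).
\]
Now use \eqref{sharp}, $\pa_\theta=i\xi_2/\ep$ and $\|L\hat Z-L_0\Pi\hat Z\|\lesssim X(\hat Z)$. It follows that $\Re(M_\ep^\sharp\hat F,\hat Z)$ equals the integral of $\kappa(M\hat Z,\hat Z)-\mathcal E[M](\hat Z)$, up to $O(\ep X\|Z\|+\ep^2\|Z\|^2)$. Since $|\Pi^\perp M\Pi|\lesssim\min(1,|\xi|)$, we also have
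\[
|(M_\ep^\sharp\hat F,\hat Z)|\lesssim\|\Pi\hat F\|\|Z\|+\|\hat F\|(X+\ep\|Z\|).
\]
Altogether,
\[
X_0(Z)^2+\kappa\|Z\|^2\lesssim\|F\|(\|Z\|+X)+\ep X^2+\ep X\|Z\|+\ep^2\|Z\|^2 .
\]
Lemma \ref{LH} and Young's inequality give \eqref{REI}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

Either $\ell\le1$, or all functions are $\pi$-periodic in $\theta$. In the second case the mode $n=1$ is absent, and every statement about it is to be omitted.

\subsection{Preliminaries}

Write $\|\cdot\|_{(r)}$ for the norm of $L^2_tH^r_s$.

\begin{Lemma}\label{Lsc}
Let $n\in\{0,1\}$ and $0\le\hat\kappa\le K$. Let $A$ vanish for $t\le-1$, and let $S_n(\pa_s)A$, $y\pa_\tau A$ and $\hat\kappa A$ belong to $L_t^2H_s^{-3}$. Then
\[
\|S_n(\pa_s)A\|_{(-3)}\le C_K\|(y\pa_\tau+\hat\kappa-\mathcal M_n)A\|_{(-3)} .
\]
\end{Lemma}
\begin{proof}
We first prove an estimate in $L^2(\R_s)$. For $\Re\mu\ge0$, $\mu\neq0$ and $G=(\mu y+\hat\kappa-S_n(\pa_s))A$, we claim that
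\begin{equation}\label{ode}
\|S_n(\pa_s)A\|+\hat\kappa\|A\|+|\mu|\|yA\|\lesssim\|G\|
\end{equation}
whenever the left side is finite.

Let $n=0$ and $p=\pa_sA$. Then
\[
\Re\big((\pa_s-\tfrac32)G,p\big)=\Re\mu\,\|y^{1/2}p\|^2+\hat\kappa\|p\|^2+3\alpha\big(\|\pa_sp\|^2+\tfrac34\|p\|^2\big).
\]
So $\|p\|_{H^1}\lesssim\|G\|$. Since $\sqrt2\,|\mu y+\hat\kappa|\ge|\mu|y+\hat\kappa$, \eqref{ode} follows.

Let $n=1$. After a translation in $s$ we may assume $|\mu|=1$. As $\Re c_1>0$, a unimodular factor makes the real parts of both $\mu$ and $c_1$ uniformly positive. Pairing with $(1+y)A$ then gives $\|yA\|+\|A\|_{H^2}\lesssim\|G\|+\|A\|$. Near $s=+\infty$ the last term is absorbed by $\|yA\|$. Near $s=-\infty$ the coefficient $y$ is small, and we estimate $A$ by a cutoff, the Fourier transform and \eqref{ImS}. Hence, for some $s_1$,
\[
\|yA\|+\|A\|_{H^2}\lesssim\|G\|+\|A\|_{H^1(-s_1,s_1)} .
\]
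If \eqref{ode} failed, compactness would give admissible $\mu,\hat\kappa$ and a nonzero $A\in H^2$ with $G=0$.

By \eqref{ImS}, the equation $S_1(z)=\hat\kappa$ has no imaginary root for any $\hat\kappa\ge0$. Letting $\hat\kappa\to\infty$, we see that its roots satisfy $\Re z_-<0<\Re z_+$. These are the exponents at the regular singular point $y=0$. Square integrability at $-\infty$ therefore forces $A$ to be a multiple of
\[
e^{(z_++z_-)s/2}\,I_{\frac23(z_+-z_-)}\Big(\tfrac43\sqrt{\mu y/c_1}\Big),
\]
where $I_\varkappa$ is the modified Bessel function. Now $|\arg(\mu/c_1)|<\pi$, and $I_\varkappa(x)\sim e^x/\sqrt{2\pi x}$ along rays with $|\arg x|<\pi/2$ \cite[\S7.23]{Wa}. So this function is not in $L^2$, which proves \eqref{ode}.

To pass to $H^{-3}$, write $A=(N-\frac32-\pa_s)^3\tilde A$. Then
\[
(N-\pa_s)^{-3}G=\mu y\tilde A+(I+O(N^{-1}))(\hat\kappa-S_n(\pa_s))\tilde A .
\]
For large $N$ the error is absorbed, so \eqref{ode} also holds in $H^{-3}$.

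Finally, \eqref{pert} gives two bounds in $H^{-3}$:
\[
\|(\mathcal M_n-S_n)A\|\lesssim(2+\tau)^{-1}\|S_nA\|,\qquad\|(\mathcal M_n-S_n)A\|\le\eta\|S_nA\|+C_\eta\|yA\| .
\]
For the second, note that the coefficients are small where $y$ is small, and interpolate elsewhere. The second bound and Plancherel's theorem on a line $\Re\mu=\gamma$, with $\gamma$ large, give the lemma with the weight $e^{-\gamma\tau}$ on both sides. Now take $\Re\mu=0$. By the first bound the perturbation is absorbed for $\tau\ge T$, with $T$ large. For $\tau\le T$ it is controlled by the weighted estimate.
\end{proof}

\subsection{Estimates of the remainder}

We now remove the term $\ep^2\|Z\|^2$ from \eqref{REI}.

\begin{Proposition}\label{P0}
For $Z\in\cX_0$ we have $\tn Z_0\le C\ep^{-2}|PZ|_0$.
\end{Proposition}
\begin{proof}
Put $F=PZ$, $\mathfrak F=\ep^{-2}|F|_0$ and $X=X(Z)$, and assume $\mathfrak F<\infty$. If $\kappa>0$, the continuity equation shows that $\sigma\in L^2$. If $\kappa\ge K\ep^2$ with $K$ large, \eqref{REI} and Lemma \ref{LH} give the claim. So let $\hat\kappa=\kappa/\ep^2\le K$.

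Let $Z_n$ be the Fourier coefficients of $Z$ in $\theta$, and let $\sigma^\circ=\pi_0Z_0$. Put
\[
[Z]=\|w\|+\|\sigma-\sigma^\circ\|+\|\pa_s\sigma^\circ\|_{(-1)}<\infty .
\]

\emph{Step 1. Amplitude equations.} For $n=0,1$ put
\[
A_n=\pi_nZ_n+\ep\,(y^{-1}\pi_n^1y)Z_n .
\]
Since $\pi_0^1r_0=0$, we have $\|A_n-\pi_nZ_n\|_{(-1)}\lesssim\ep[Z]$. Apply $\pi_n+\ep\pi_n^1$ to the equation, expanded as in \eqref{exp}. The terms of order $1$ and $\ep$ cancel by \eqref{Qn}. The term $b\cdot d\sigma$ has norm $O(\ep^3X)$, by \eqref{sob} and \eqref{b}. The function $\sigma^\circ$ enters $L_1,L_2,L_3^\ep$ only through $\pa_s\sigma^\circ$, and all $\zeta$-derivatives of $Z$ which occur are bounded by $X$. We obtain
\begin{equation}\label{amp}
(y\pa_\tau+\hat\kappa-\mathcal M_n)A_n=G_n,\qquad
\|G_n\|_{(-3)}\lesssim\mathfrak F+X+\ep[Z]+\|Z_n-r_n\pi_nZ_n\| .
\end{equation}

\emph{Step 2. The dissipation.} We claim that
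\begin{equation}\label{Xb}
X\lesssim\ep([Z]+\mathfrak F).
\end{equation}
Choose $\chi\in C_c^\infty(\R_s)$ with $\int\chi=\int y\chi=1$. Put
\[
\mathfrak a=\chi*A_0,\qquad Z^\circ=\big(\mathfrak a,\ (-3\alpha,\tfrac12,0)\,d_1\mathfrak a\big).
\]
Then $\|Z-Z^\circ\|\lesssim[Z]$, and $\|\pa_s^j\mathfrak a\|\lesssim[Z]$ for $j\ge1$. In particular $X(Z^\circ)\lesssim\ep[Z]$.

Let $J=\ep^2(\mathfrak F+X+[Z])$. By \eqref{amp}, $\|(y\pa_t+\kappa)A_0\|_{(-3)}\lesssim J$. Also
\[
(y\pa_t+\kappa)\mathfrak a=(y\chi)*(y\pa_t+\kappa)A_0+\kappa\,((1-y)\chi)*A_0,
\]
and the last kernel has mean zero. Hence $\kappa\|\mathfrak a\|\lesssim J$. It follows that $\kappa\|A_0\|_{(-3)}\lesssim J$, and so $\|y\pa_tA_0\|_{(-3)}\lesssim J$. Therefore $\|(y\pa_t+\kappa)\pa_s^j\mathfrak a\|\lesssim J$ for every $j\ge0$.

The terms of order $\ep$ in $LZ^\circ$ cancel. Thus $PZ^\circ-(y\pa_t+\kappa)Z^\circ$ is $\ep^2$ times a combination of the $\pa_s^j\mathfrak a$ with $j\geq1$, and $|PZ^\circ|_0\lesssim J$. Proposition \ref{PA}, applied to $Z-Z^\circ$, gives $X\lesssim\ep(\mathfrak F+X+[Z])$. This proves \eqref{Xb}.

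\emph{Step 3. Phase mixing.} Let $j\in\{0,\pm1\}$, $n\in\mathbb Z\setminus\{j\}$ and $A=\pi_jZ_n$. For real $\omega$ and $0<\eta\le1$, we have $|\omega y+n-j|\ge c\eta$ outside an $s$-interval of length $\eta$. A Fourier transform in $t$ and Poincar\'e's inequality around this interval give
\[
\|A\|\lesssim\eta\|\pa_sA\|+\eta^{-1}\|(y\pa_t+\kappa+i(n-j))A\| .
\]
Sum the squares over $n$. The first norm on the right contributes $O(X/\ep)$. By the equation, the second contributes $O(\|F\|+X+\ep[Z])$. Take $\eta=\sqrt\ep$ and use \eqref{Xb}:
\begin{equation}\label{nonres}
\|\Pi^\perp Z\|^2+\sum_{j}\sum_{n\ne j}\|\pi_jZ_n\|^2\lesssim\ep([Z]+\mathfrak F)^2 .
\end{equation}

\emph{Step 4. The resonant modes.} Lemma \ref{Lsc} and \eqref{amp}--\eqref{nonres} give
\[
\|\pi_1Z_1\|_{(-1)}+\|\pa_s\sigma^\circ\|_{(-2)}\lesssim\mathfrak F+\sqrt\ep\,[Z].
\]
By \eqref{Xb}, $\|\pi_1Z_1\|_{(1)}+\|\pa_s\sigma^\circ\|_{(0)}\lesssim\mathfrak F+[Z]$. Interpolate between these bounds, note that $\pi_{-1}Z_{-1}$ is the conjugate of $\pi_1Z_1$, and add \eqref{nonres}. We get
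\[
[Z]^2\lesssim(\mathfrak F+\sqrt\ep\,[Z])(\mathfrak F+[Z]).
\]
Hence $[Z]\lesssim\mathfrak F$. Now \eqref{Xb} and Lemma \ref{LH} complete the proof.
\end{proof}

\subsection{Higher derivatives and solvability}

\begin{Proposition}\label{Pm}
Let $F$ vanish for $t\le t_0$, with $|F|_m<\infty$. Then $P_{b,0}Z=F$ has a unique solution $Z\in\cX_m$, and $\tn Z_m\le C\ep^{-2}|F|_m$.
\end{Proposition}
\begin{proof}
\emph{A priori estimate.} Let $Z\in\cX_m$ and $F=P_{b,\kappa}Z$, with $0\le\kappa\le\kappa_1$. We show by induction on $k\le m$ that
\begin{equation}\label{ind}
\tn Z_k\lesssim J:=|F|_m+\sum_{j\le m}\tn{\pa_t^jZ}_0+\ep\tn Z_m .
\end{equation}
This is clear for $k=0$. All commutators with the last bracket of \eqref{P} are $O(\ep\tn Z_m)$. For $b\cdot d$, this follows from \eqref{b} and \eqref{sob}, which even give $O(\ep^3\tn Z_m)$.

Let $\Gamma$ be a word of length $k$ without $d_3$ which is not a power of $\pa_t$. Then $\|\Gamma Z\|\le\tn Z_{k-1}$. Lemma \ref{LH} and the interpolation inequality $X_0\le\eta X+C_\eta\|\cdot\|$ give
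\[
\tn{\Gamma Z}_0\lesssim|P\Gamma Z|_0+\tn Z_{k-1}.
\]
By \eqref{comm}, $|[\Gamma,L]Z|_0\lesssim\tn Z_{k-1}+\ep\tn Z_m$. Up to terms with a factor $\ep$, the commutator $[\Gamma,D]$ consists of words of length $k$ with one more letter $d_2$. A descending induction on the number of letters $d_2$ gives $\tn{\Gamma Z}_0\lesssim J$.

Next consider $\Gamma\pa_\zeta^j$, with $|\Gamma|+j=k$ and $\Gamma$ free of $d_3$, by induction on $j\ge1$. The only quantities not covered by smaller $j$ are $\Gamma\pa_\zeta^{j+1}\sigma$ and $\Gamma\pa_\zeta^{j+2}w$. We bound the first by applying $\Gamma\pa_\zeta^j$ to \eqref{Theta}, with the same descending induction. We then read off the second from the momentum equations. This proves \eqref{ind}.

The time-dependent coefficients of $P_{0,\kappa}$ carry a factor $\ep$ and depend on $t$ only through $\ep^2t$. Hence $|[\pa_t^j,P]Z|_0\lesssim\ep^3\tn Z_m$. Proposition \ref{P0} gives $\tn{\pa_t^jZ}_0\lesssim\ep^{-2}|F|_m+\ep\tn Z_m$. With \eqref{ind}, we get
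\begin{equation}\label{apr}
\tn Z_m\lesssim\ep^{-2}|P_{b,\kappa}Z|_m .
\end{equation}

\emph{Existence for large $\kappa$.} Let $P^0$ be the decoupled operator consisting of $D+\kappa+(\bar b+b)\cdot d$, acting on $\sigma$, and of $D+\kappa$ minus the viscous part of $L$, acting on $w$. The first is inverted by characteristics. The second is inverted by a Laplace transform in $t$, the Lax--Milgram lemma and difference quotients. Both inverses preserve vanishing for $t\le t_0$.

Give each word $\Gamma$ the weight $\kappa^{m-|\Gamma|}$ in $\|\cdot\|_m$. The usual energy estimates, with normal derivatives of $w$ recovered from the equation, give
\[
\kappa(\|\sigma\|_m+\|d\sigma\|_m)\lesssim\|f\|_m+\|df\|_m,\qquad
\kappa\|w\|_m+\|(Dw,dw,d^2w)\|_m\lesssim\|g\|_m,
\]
uniformly for large $\kappa$. Thus $(P-P^0)(P^0)^{-1}$ maps $(f,g)$ to a pair of sizes $O(g)$ and $O(\kappa^{-1}+\ep)(f,g)$. Its square is a contraction for $\kappa=\kappa_1$ large and $\ep$ small. This fixes $\kappa_1$ independently of $\ep$, and $P_{b,\kappa_1}$ is onto.

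\emph{Continuation in $\kappa$.} For $\kappa>0$, the continuity equation and \eqref{apr} give $|Z|_m\le C_{\ep}(1+\kappa^{-1})|P_{b,\kappa}Z|_m$. By Neumann series, surjectivity extends from $\kappa_1$ to all $\kappa\in(0,\kappa_1]$. As $\kappa\to0$, the solutions remain bounded in $\cX_m$, and a weak limit solves $P_{b,0}Z=F$. Uniqueness follows from \eqref{apr}.
\end{proof}

\subsection{The nonlinear problem}

\begin{Proposition}\label{Pnl}
Let $Z^\flat$ satisfy \eqref{bcw} and $\tn{Z^\flat}_{m+1}\le\ep^4$. Let $F$ vanish for $t\le t_0$, with $|F|_m\le\ep^7$. Then
\[
\mathcal N(Z^\flat+Z)-\mathcal N(Z^\flat)=F
\]
has a unique solution $Z\in\cX_m$ with $\tn Z_m\le\ep^4$. It satisfies $\tn Z_m\le C\ep^{-2}|F|_m$.
\end{Proposition}
\begin{proof}
Write $\mathcal Q(Z)=\mathcal Q(Z,Z)$. Start from $Z^0=0$ and use Proposition \ref{Pm} to solve
\[
P_{w^\flat+w^j,0}\,Z^{j+1}=F+\big(-w^j\cdot d\sigma^\flat,\ \mathcal Q(Z^\flat+Z^j)-\mathcal Q(Z^\flat)\big).
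\]
As long as $\tn{Z^j}_m\le\ep^4$, \eqref{sob} gives $\tn{Z^{j+1}}_m\lesssim\ep^{-2}|F|_m+\ep\tn{Z^j}_m$. So the iterates obey the stated bounds. For differences, Proposition \ref{P0} and \eqref{sob} give
\[
\tn{Z^{j+1}-Z^j}_0\lesssim\ep\tn{Z^j-Z^{j-1}}_0 .
\]
This yields convergence, and the same estimate yields uniqueness.
\end{proof}

We also need the pointwise bound
\begin{equation}\label{sup}
(1+|s|)^{-1/2}|\sigma|+|w|+|dZ|\lesssim\ep^{-2}\tn Z_6\qquad(Z\in\cX_6).
\end{equation}
By \eqref{sob}, only $\sigma^\circ$ needs an argument. Regard $(y,t)$ as cylindrical coordinates in $\R^3$. The Dirichlet integral of $\sigma^\circ$ is then comparable with $\|y\pa_t\sigma^\circ\|^2+\|\pa_s\sigma^\circ\|^2$, and $\sigma^\circ$ vanishes on a half-space. The axis is removable, so Sobolev's inequality gives $\|\sigma^\circ\|_{L^6(\R^3)}\lesssim\ep^{-1}\tn Z_0$. Together with the pointwise bound on its derivatives, this proves \eqref{sup} for $|s|\le1$. For other $s$, integrate $\pa_s\sigma^\circ\in L^\infty_tL^2_s$. Integrability and uniform continuity also show that $Z\to0$ as $t\to\infty$, uniformly for bounded $s$.

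\begin{proof}[End of the proof of Theorem \ref{main}]
Take $N=6$ in Proposition \ref{Papp}. Let $\chi(t)$ be smooth, zero for $t\le-1$ and one for $t\ge-\frac12$. Then $|\chi E|_m\lesssim\ep^{10}$ for each $m$. Apply Proposition \ref{Pnl} with $t_0=-1$, $Z^\flat=0$, $F=-\chi E$ and a large fixed $m$. We obtain $Z^{\rm ref}$ with $\tn{Z^{\rm ref}}_m\lesssim\ep^8$, and it is axisymmetric by uniqueness. By \eqref{nl}, $U_\ep=\bar U\oplus Z^{\rm ref}$ solves \eqref{sys}, \eqref{bc} for $t\ge0$.

Given $Z^{\rm in}$, compute from the equation the formal time derivatives $Z^{(j)}$, $j\le8$, at $t=0$ of a perturbation of $U_\ep$ with this datum. They are supported in the support of $Z^{\rm in}$. If $k$ and the above $m$ are large enough, they are $O(\ep^8)$ together with as many derivatives $d$ and $\pa_\theta$ as we need. Take a cutoff $\tilde\chi\in C_c^\infty(-1,1)$ equal to one near $0$, and put
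\[
Z^\flat=Z^{\rm ref}+\tilde\chi(t)\sum_{j\le8}\frac{t^j}{j!}Z^{(j)},\qquad
F=-\mathbf 1_{t>0}\big(\mathcal N(Z^\flat)-\mathcal N(Z^{\rm ref})\big).
\]
The bracket vanishes at $t=0$ together with its first seven time derivatives, so $|F|_6\lesssim\ep^8$. Proposition \ref{Pnl} with $m=6$ and $t_0=0$ gives $\tilde Z$ with $\tn{\tilde Z}_6\lesssim\ep^6$. Then $\bar U\oplus(Z^\flat+\tilde Z)$ is a classical solution with the required datum, and \eqref{sup} proves (i).

By \eqref{sup}, the estimates \eqref{r1} and \eqref{r2} reduce to the same estimates for $\bar U$. These follow from \eqref{ans} and Proposition \ref{Papp}. Finally $\bar U\to U_\ep^*$ as $t\to\infty$, and the perturbation tends to zero for bounded $s$. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{inst}}\label{s5}

Now $\lambda<0$ and $\bar U=U_\ep^*$. We may assume $\vartheta\le\frac14$. Let $\gamma_*$ be the supremum over $\xi_1$ of the spectral abscissa of $L(\xi_1,0)$. It is positive by \eqref{eig} and Lemma \ref{Lsym}. By Lemmas \ref{LK} and \ref{Lspec}, it is attained by an eigenvalue of $L_*=L(k_*,0)$ for some $k_*\ne0$. Choose $r\in C_c^\infty(-\ell,\ell)^4$ which is not annihilated by a corresponding left eigenvector. Then $|e^{tL_*}r|\ge ce^{\gamma_*t}$. Put
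\[
N'=N+k+1,\qquad\gamma=\gamma_*\Big(1+\frac\vartheta{2N'}\Big),\qquad T=\frac{N'}{\gamma_*}\log\frac1\ep .
\]

Glue the operators \eqref{lyap} for bounded $\xi_1$ with $M_\infty$ for large $\xi_1$. This gives a symbol $M(\xi_1)$ with
\[
c\le M\le C,\qquad|\xi_1||M-I|\le C,\qquad\Re(M(L-\gamma)Z,Z)\le-c|Z|_V^2 .
\]
It is also bounded on $V$, because $e^{tL^*}$ maps $H$ into $V$ with norm $O(t^{-1/2})$ for small $t$.

Let $\chi_0\in C_c^\infty(-1,1)$ equal one near $0$. Define
\[
\chi=\chi_0(\ep^{-1/4}s)\,e^{-\sqrt{1+s^2/\ep}},\qquad
Z^a=\ep^{N'}\chi_0(\ep^{-1/2}s)\Re\big(e^{ik_*s/\ep}e^{tL_*}r\big),\qquad Z^{\rm in}=Z^a(0)/\chi .
\]
Then $\|Z^{\rm in}\|_{C^k}\le\ep^N$ for small $\ep$. Suppose that a solution with this datum satisfies \eqref{close} up to time $T$. From now on norms are taken in $(s,\zeta)$ at fixed time. The function $Y=\chi Z-Z^a$ vanishes at $t=0$. Writing $Y_\sigma$ for its first component, we have
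\[
\pa_tY-LY+(y^{-1}\bar b_1d_1Y_\sigma,0)=G,\qquad
\|G\|_{V^*}\lesssim\ep^\vartheta\big(\|Y\|_V+\ep^{N'+1/4}|e^{tL_*}r|_V\big)+O(\ep^\infty).
\]
Indeed, $y=1+O(\ep^{1/4})$ on the support of $\chi$, and $|d_1\chi|+|d_1^2\chi|\lesssim\sqrt\ep\,\chi+O(\ep^\infty)$. The operator $\mathcal R$ maps $V$ into $V^*$, by the structure listed after \eqref{P}. The function $Z^a$ solves the linear equation up to a relative error $O(\sqrt\ep)$. By \eqref{close}, all nonlinear terms, including $w\cdot d\sigma$, are bounded by $C\ep^\vartheta(|w|+|dw|)$.

Pair the equation with $MY$. The transport term contributes $O(\ep)\|Y\|^2$, by integration by parts and the bound on $M-I$. Since $\gamma>\gamma_*$, the integral $\int_0^\infty e^{-2\gamma t}|e^{tL_*}r|_V^2\,dt$ is finite. We obtain
\[
\|Y(T)\|\lesssim e^{\gamma T}\ep^{N'+1/4+\vartheta}=\ep^{1/4+\vartheta/2}.
\]
On the other hand $\|Z^a(T)\|\ge c\ep^{1/4}$, because $k_*\ne0$. By \eqref{close}, $\|\chi Z(T)\|\lesssim\ep^{1/4+\vartheta}$. These three bounds are incompatible for small $\ep$, which proves the theorem.\hfill$\Box$

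\end{document}
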